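\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\av}{av}

\title{Continuous transition and failure of two-exponent scaling in the
random-field Ising model on the Dyson hierarchical lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze the critical point of the random-field Ising model on the Dyson
hierarchical lattice with couplings $J(r)\sim r^{-\alpha}$, where
$\alpha=3/2-\eps$ and $\eps>0$ is small. The temperature is zero or
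sufficiently low, and the fields belong to a class containing the Gaussian and
Bernoulli distributions. We prove that the magnetization vanishes continuously
at the end of the ferromagnetic phase and obeys non-classical power laws there.
The exponent of the critical free-energy fluctuations is
$\theta=\alpha-1+(1+o(1))\eps/\log(1/\eps)$. Hence the relations
$\theta=\alpha-1$, $\bar\eta=2\eta$ and $\delta=1/(3-2\alpha)$, which have been
regarded as exact for this model, are false. The proof controls the
renormalization flow of the random free energy of a block at all scales.
\end{abstract}

\noindent\textbf{Keywords:} Random-field Ising model, Dyson hierarchical lattice,
critical exponents, renormalization group

\section{Introduction}

A chain of Ising spins with couplings $J(r)\sim r^{-\alpha}$ orders at low
temperature when $1<\alpha<2$. Dyson~\cite{Dyson} proved this by way of a
hierarchical lattice, on which the block-spin transformation can be carried out
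exactly. On the same lattice, non-classical critical exponents were later derived
rigorously~\cite{BS,CE}.

According to Imry and Ma~\cite{IM}, a quenched random field moves the threshold
to $\alpha=3/2$. Aizenman and Wehr~\cite{AW} excluded order in the chain for
$\alpha\ge3/2$, and Cassandro, Orlandi and Picco~\cite{COP} established it on part
of the interval $(1,3/2)$. Okuyama and Ohzeki~\cite{OO} covered the whole interval
on the hierarchical lattice, and Ding, Huang and Maia~\cite{DHM} then did so for
the chain. Like the results for the short-range model~\cite{BK,DZ}, these proofs
of order concern weak disorder. They do not say how order is lost as the disorder
grows.

Two questions about this transition have been debated for decades. The first is
whether it is continuous. In mean-field theory it is of first order at low
temperature for Bernoulli fields~\cite{Aharony}. The second is the number of
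independent exponents. At a continuous transition, the free energy of a system
of size $\ell$ is expected to fluctuate on a scale $\ell^\theta$ with
$\theta>0$~\cite{BM,Fisher}. Schwartz and Soffer~\cite{SS} derived
$\theta\ge2-\eta$, or equivalently $\bar\eta\le2\eta$, and argued that equality
holds~\cite{SS2}. This is called two-exponent scaling. Non-rigorous
renormalization calculations speak against it for Euclidean
models~\cite{Young,TBT}. For the hierarchical model, however, it has been taken
as exact since the work of Rodgers and Bray~\cite{RB}; see
\cite[Sec.~III\,B]{MG} and \cite[Eqs.~(13)--(17), (33)]{PR}. For $4/3<\alpha<3/2$
it predicts
\begin{equation}\label{pred}
f_N\sim2^{-(3-2\alpha)N},\qquad\theta=\alpha-1,\qquad\delta=\frac1{3-2\alpha},
\end{equation}
where $f_N$ is the critical mean squared magnetization of $2^N$ spins.

We answer both questions for the hierarchical model with $\alpha$ close to
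$3/2$. The transition is continuous, also for Bernoulli fields. The predictions
(\ref{pred}) are correct to first order in $\eps=3/2-\alpha$, but they fail at
order $\eps/\log(1/\eps)$, and we compute the correction. We know of no earlier
rigorous treatment of a non-classical critical point of a random-field Ising
model.

The proof follows the free energy of a block as a function of an external
field, which is also the object of the numerical recursion in~\cite{MG}. The
critical point is selected by a shooting argument in the manner of~\cite{BS}.
In the ordered phase we combine Dyson's recursion with concentration, an idea
taken from~\cite{OO}. At strong Gaussian disorder we use the average of the
fields over a block, as in~\cite{AW}.

Section~2 states the theorem, Section~3 proves it, and Section~4 describes what
remains open.

\section{Model and result}

We use the model of~\cite{OO}. A block of level $n$ is a set
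$\{(j-1)2^n+1,\dots,j2^n\}$, and $S_b$ is the sum of the spins $\sigma_i=\pm1$ in
a block $b$. For $2^N$ spins with total spin $S$,
\[
H_N^{\rm RF}=-\sum_{n=1}^N2^{-\alpha n}\sum_{b\text{ of level }n}S_b^2
-h\sum_{i=1}^{2^N}h_i\sigma_i,\qquad h>0 .
\]
The $h_i$ are i.i.d.\ and symmetric, with $\E h_i^2=1$ and
$\E e^{xh_i}\le e^{x^2/2}$ for all $x$. The standard Gaussian and the symmetric
Bernoulli distributions qualify. The Gibbs average at inverse temperature $\beta$
is $\langle\cdot\rangle$. At $\beta=\infty$ it is the uniform average over ground
states, and $\beta^{-1}\log\Tr e^{-\beta H}$ means $-\min H$. Put
\[
f_N=2^{-2N}\E\langle S^2\rangle,\qquad m^2=\liminf_{N\to\infty}f_N,\qquad
h_c=\inf\{h>0:m^2=0\}.
\]
The magnetization $M(B)$ in a uniform field $B$ is the right derivative of the
convex function
$\lim_N2^{-N}\beta^{-1}\log\Tr e^{-\beta(H_N^{\rm RF}-BS)}$. This limit exists
almost surely and in mean, and is deterministic, because the levels above $n$
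contribute $O(2^{(1-\alpha)n})$ per spin. The exponential Chebyshev inequality
gives $m^2\le M(0)^2$. Finally, $F_N^+,F_N^-,F_N^0$ denote
$\beta^{-1}\log\Tr e^{-\beta H_N^{\rm RF}}$ with the trace restricted to $S>0$,
$S<0$, $S=0$.

Let $\eps=3/2-\alpha$, let $Z$ be standard Gaussian, and set
\[
q(K)=\Pr(|Z|>K),\qquad r(K)=\E(|Z|-K)_+^2,\qquad\psi=2q+r .
\]
Define $K_*$, $\kappa$ and $a_*$ by
\[
\psi(K_*)=2\eps\log2,\qquad\kappa=\frac{r(K_*)}{\log2},\qquad
a_*=\frac{2}{(2^\alpha-1)(1-2^{1-\alpha})}.
\]
Since $r(K)\sim2q(K)/K^2$, we have $K_*^2\sim2\log(1/\eps)$ and
$\kappa\sim\eps/\log(1/\eps)$ as $\eps\to0$. The symbol $\asymp$ means equality
up to absolute constant factors.

\begin{theorem}\label{main}
There are absolute constants $\eps_0,c,C>0$ such that the following holds for
$0<\eps<\eps_0$ and $\eps^{-C}\le\beta\le\infty$.
\begin{enumerate}
\item[(i)] $h_c=(1+O(\eps^c))\,a_*/K_*$.
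\item[(ii)] Both $m^2$ and $M(0)$ are positive for $h<h_c$, vanish at $h=h_c$,
and tend to zero as $h\to h_c$.
\end{enumerate}
At $h=h_c$, for all sufficiently large $N$:
\begin{enumerate}
\item[(iii)] $f_N=2^{-(3-2\alpha-\kappa_N)N}$ with
$|\kappa_N-\kappa|\le\eps^{1+c}$.
\item[(iv)] $M(B_N)\asymp\sqrt{f_N}$ for $B_N=2^{-(\alpha-1)N}\sqrt{f_N}$.
\item[(v)] With $E_N=2^{(2-\alpha)N}f_N$, we have with probability at least $0.99$
\[
|F_N^+-F_N^-|\asymp E_N/K_*,\qquad\min(F_N^+,F_N^-)-F_N^0\ge cE_N .
\]
\end{enumerate}
For Gaussian fields, moreover:
\begin{enumerate}
\item[(vi)] $m^2=M(0)=0$ for all $h\ge(1+o(1))h_c$, where $o(1)$ refers to
$\eps\to0$.
\end{enumerate}
\end{theorem}

With $\ell=2^N$, define the critical exponents by $E_N=\ell^\theta$,
$\ell f_N=\ell^{4-\bar\eta}$, $M(B_N)/B_N=\ell^{2-\eta}$ and $M(B)=B^{1/\delta}$.
Parts (iii) and (iv) and the monotonicity of $M$ give the following.

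\begin{corollary}
As $N\to\infty$ or $B\downarrow0$, all limit points of these exponents satisfy
$2-\eta=\alpha-1$ and, up to errors $O(\eps^{1+c})=o(\kappa)$,
\[
\theta=\alpha-1+\kappa,\qquad2\eta-\bar\eta=\kappa,\qquad
\frac1\delta=3-2\alpha-\kappa .
\]
In particular, all three predictions in (\ref{pred}) fail for small $\eps$.
\end{corollary}

\begin{remark}
For $\beta<\infty$, part (v) gives the activated critical dynamics predicted
in~\cite{Fisher}, as a lower bound. A reversible single-spin-flip dynamics with
rates at most one changes the sign of $S$ only through $S=0$. Testing the
Dirichlet form with the indicator of the less likely sign shows that its
relaxation time is at least $2^{-N-1}e^{c\beta E_N}$ on the event in (v).
\end{remark}

\section{Proof of Theorem \ref{main}}

We first describe the mechanism. A large block behaves like a single spin in an
almost Gaussian random field $W$. We measure $W$ in units of the field that
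ordered surroundings exert on the block. With probability $q$ we have $|W|>1$,
and then the block no longer follows its surroundings. Its spins are lost to the
effective spin at the next level, and the field that it passes on is clipped to
$\pm1$. The critical point is where these effects balance the Imry--Ma gain
$2^\eps$ per level. Since $q\asymp\eps$, we need errors $O(\eps^{1+c})$,
uniformly in the level.

Constants $C,c$ and those in $O(\cdot)$ are absolute, and $o(1)$ refers to
$\eps\to0$, uniformly in everything else. Except in the proof of (vi), we assume
$h\le a_*/(K_*-1)$.

\subsection{Rescaled blocks}

Put $\lambda=2^{1-\alpha}\in(2^{-1/2},0.7072)$, $\mu=1-\lambda$ and
$J_n=2\sum_{i>n}2^{-\alpha i}$. Then $J_{n+1}=\lambda J_n/2$ and $a_*=J_0/\mu$.
The Hamiltonian $\hat H_n=H_n^{\rm RF}-J_nS^2/2$ satisfies
\begin{equation}\label{rec}
\hat H_{n+1}=\hat H_n(\vec\sigma_1)+\hat H_n(\vec\sigma_2)-J_nS_1S_2 .
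\end{equation}
Subscripts $1,2$ refer to two children of level $n$, a bar to their average, and
a prime to their parent.

A unit $\Lambda$ for the spin of a level-$n$ block determines a field unit
$a=J_n\Lambda/\mu$ and an energy unit $e=a\Lambda$. Define
\[
u(s)=\frac1{\beta e}\log\Tr_{\{S=\Lambda s\}}\exp(-\beta\hat H_n),\qquad
g(x)=\max_s\{u(s)+xs\}.
\]
Let $\varphi$ be the right derivative of $g$, which is the largest maximizer.
The \emph{deficit} of $s$ at $y$ is $\Delta=g(y)-u(s)-ys$. By convexity, for every
$\zeta>0$,
\begin{equation}\label{def}
\varphi(y-\zeta)-\Delta/\zeta\le s\le\varphi(y+\zeta)+\Delta/\zeta .
\end{equation}
Reversing all $h_i$ replaces $g(x)$ by $g(-x)$ and preserves the law. We call the
resulting version of a quantity or statement its \emph{mirror image}.

Let $\hat g,\hat\varphi$ be the functions of the parent in the unit $2\Lambda$,
and put
\[
\cE_x(s_1,s_2)=u_1(s_1)+u_2(s_2)+\mu s_1s_2+\lambda x(s_1+s_2),\qquad
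\vartheta=\frac{n+1}{\beta e}.
\]
A child's spin takes $2^n+1$ values, so (\ref{rec}) gives
$0\le2\lambda\hat g(x)-\max\cE_x\le\vartheta$. Call a pair \emph{optimal} at $x$
if $\cE_x\ge\max\cE_x-\vartheta$ there. Some optimal pair has
$\bar s=\hat\varphi(x)$. In an optimal pair, $s_i$ has deficit at most
$\vartheta$ at $y_i=\lambda x+\mu s_{3-i}$.

From now on
\[
\gamma=10^{-8},\quad p_{\min}=\eps^{1/(2\gamma)},\quad\zeta=p_{\min}^2,\quad
k=\lceil3\log(1/p_{\min})\rceil,\quad\beta\ge\zeta^{-3}.
\]
We choose the units recursively:
\[
\Lambda_0=1,\qquad\Lambda_{n+1}=2\rho_n\Lambda_n,\qquad
\rho_n=\E[\hat g(1+\zeta)-\hat g(1)]/\zeta .
\]
The parent then has $g'(x)=\rho^{-2}\hat g(\rho x)$ and
$\varphi'(x)=\hat\varphi(\rho x)/\rho$. We will always have $\rho=1+o(1)$. Hence
$e_{n+1}/e_n=2\lambda\rho^2\ge1.4$ and $\vartheta\le\zeta^3$.

The effective random field and its variance are
\[
Y=\frac{g(1)-g(-1)}2,\qquad W=\frac{Y_1+Y_2}{2\lambda},\qquad
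v_n=\E W^2=2^{-2\eps}\E Y^2 .
\]
The small parameters at level $n$, whose index we usually omit, are
\[
p=\max\{\exp(-1/(2v_n)),p_{\min}\},\quad L=\log(1/p),\quad\tau=p^\gamma,\quad
w=\tau^{100},\quad t=w^3 .
\]
Note that $v\le1/(2L)$, $\tau\ge\eps^{1/2}$ and $2^{-k/2}\le\lambda^k\le p^{1.03}$.
With $I=[1-w,1+w]$, put
\[
\Omega=\varphi(1+w)-\varphi(1-w),\qquad\omega_n=\E\Omega,\qquad
V=\sup_I|\varphi-1|,
\]
\[
A=\sup_x\big(|\varphi(x)|-1-p^{1/3}(|x|-1)_+\big)_+ .
\]
At level $0$ let $D=\varphi(1)-1$. For a parent let
$1+D'=[\hat g(1+\zeta)-\hat g(1)]/(\rho\zeta)$, so that $\E D'=0$. Under (A1)
below, $1+D$ is an average of values of $\varphi$ on $I$. Thus $V\le|D|+\Omega$.

To describe where $\varphi$ passes from about $-1$ to about $1$, let $\xi^+$ be
the smallest $y\in[-1,1]$ such that
\begin{equation}\label{tol}
\varphi(x)\ge1-t(1+w-x)
\end{equation}
for all $x\in(y,1]$. Let $-\xi^-$ be the mirror image of $\xi^+$. Then
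$\xi^-\le\xi^+$, and we put $\chi=\max(\xi^+,-\xi^-)$. A block is \emph{tame} if
$A\le p^{1/3}$. It is \emph{sharp} if it is tame and $\xi^+=\xi^-=:\xi$. Since
$Y=\frac12\int_{-1}^1\varphi$, tame blocks have $Y\ge-\xi^+-Ct$ and sharp blocks
have $Y=-\xi+O(t)$. A sharp block with $|\xi|<1$ satisfies
\begin{equation}\label{shape}
g(x)=g(\xi)+|x+Y|+O(t(1+x^2))\qquad(x\in\mathbb R).
\end{equation}
We write $\cl(x)=\max(-1,\min(x,1))$.

\subsection{Estimates that hold at every scale}

Call level $n$ \emph{admissible} if $p_i\le\eps^{0.9}$ and
$\omega_i\le p_i\tau_i^{-10}$ for all $i\le n$. Then
$L\asymp k\asymp\log(1/\eps)$, and every fixed power of $L$ is $o(1/\tau)$.

\begin{proposition}\label{apriori}
If level $n$ is admissible, the following hold at each level $i\le n+1$, with the
parameters of that level.
\begin{enumerate}
\item[(A1)] If $i\ge1$, then
$|\rho_{i-1}-1|+|v_i-2^{-2\eps}v_{i-1}|\le p\tau^{-11}$. Moreover
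$Y=\rho_{i-1}^{-2}\cl(W)+R$ with $\E|R|\le p\tau^{80}$, where $W$ is formed from
the children of the block.
\item[(A2)] $\E V\le p\tau^{-12}$.
\item[(A3)] $\E\exp(A/\sqrt p)\le3$.
\item[(A4)] For $0\le y\le1-w$,
\[
\Pr(\text{not sharp},\ \chi\ge y)\le G(y):=w^{-8}(1-y)^3p^{0.03+0.97y^2}.
\]
\end{enumerate}
\end{proposition}

By (A1),
\begin{equation}\label{slow}
|v_i-v_{i-1}|\le\eps^{0.8},\qquad|L_i-L_{i-1}|\le\eps^{3/4}.
\end{equation}
Thus $p,\tau,w,t$ change only by factors $1+o(1)$ over $O(k)$ levels. By (A3),
blocks that are not tame contribute $O(p^{10})$ to the expectation of any
quantity bounded by a fixed polynomial in $A$. We use both facts freely.

At level $0$, $\varphi$ jumps from $-1$ to $1$ at $-hh_1/a_*$. The block is sharp,
$A=0$ and $Y=\cl(hh_1/a_*)$. The sub-Gaussian assumption gives
\begin{equation}\label{start}
v_0=h^2/a_*^2+O(\eps^{0.9}),\qquad\E|D|+\E V+\omega_0\le Cp .
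\end{equation}
So (A1)--(A4) hold at level $0$. In the next four lemmas we assume that level $n$
is admissible and that (A1)--(A4) hold up to level $n$.

\begin{lemma}\label{gauss}
For $0\le y\le1$ we have $\Pr(|Y|\ge y)+\Pr(|W|\ge y)\le Cp^{y^2}$. If $n\ge k$ and
$p>p_{\min}$, then for all $y\ge0$
\begin{equation}\label{clt}
|\Pr(W>y)-\Pr(\sqrt vZ>y)|\le\tau^8p^{\min(y,1)^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $j=\min(n,\lceil20\log_2(1/\tau)\rceil)$. On the blocks of level $n-j$ put
$\tilde Y=T=\cl(Y)$, and continue upwards by
\[
\tilde W=(\tilde Y_1+\tilde Y_2)/(2\lambda),\qquad\tilde Y'=\cl(\tilde W),\qquad
T'=(T_1+T_2)/(2\lambda).
\]
There are $O(\tau^{-20})$ blocks in this tree. By (A1) and Markov's inequality,
outside an event of probability $Cp\tau^{50}$ all $\tilde Y,\tilde W$ are within
$\tau^{10}$ of the corresponding $Y,W$.

At the top, $T'$ is a sum of i.i.d.\ symmetric terms, and its variance is
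$v+O(\sqrt p)$ by (A1) and (A3). If $j<n$, the terms are bounded by $\tau^{10}$.
Hence
\begin{equation}\label{mgf}
\log\E\exp(zT')=vz^2/2+O(L^4\tau^{20})\qquad(|z|\le5L).
\end{equation}
If $j=n$, the sub-Gaussian assumption and (\ref{start}) bound the left side by
$vz^2/2+1$. The latter bound also holds for $T_1$ at level $n$, in both cases.
Clipping decreases $\cosh$, so it holds for $\tilde W$ and $\tilde Y_1$ as well.
Taking $z=2Ly$, these four variables have tails at most $Cp^{y^2}$ for $y\le2$.
The first claim follows.

For (\ref{clt}) we may assume $y\le2$. Tilt the law of $T'$ by $\exp(zT')$ with
$z=y/v$. By the Berry--Esseen theorem, the tilted distribution function is within
$O(L^C\tau^{10})$ of that of $y+\sqrt vZ$. The function
$\one_{x>y}\exp(-z(x-y))$ has total variation $2$. Together with (\ref{mgf}), this
proves (\ref{clt}) for $T'$, with $\tau^9$ in place of $\tau^8$.

We have $\tilde W=T'$ unless a clip acts inside one of the children, say the
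first. By the first claim at the lower levels, this has probability at most
$Cp\tau^{-20}$, which suffices for $y\le0.999$. If in addition
$\max(\tilde W,T')\ge0.998$, then $T_1>1.1$ or $\max(\tilde Y_2,T_2)>0.3$. By
independence of the children, this has probability at most
$Cp^{1.21}+C\tau^{-20}p^{1.09}$. Finally, shifting $y$ by $\tau^{10}$ changes the
Gaussian tail by $O(L\tau^{10}p^{y^2})$.
\end{proof}

For $0\le z\le\sqrt2$, let $\mathcal U(z)$ be the union of two events:
\begin{itemize}
\item some child is not sharp, and $\chi_1+\chi_2\ge\max(z,1/8)$;
\item both children are sharp, $|\xi_1+\xi_2|\ge z$ and $|\xi_1-\xi_2|>1/4$.
\end{itemize}

\begin{lemma}\label{pairs}
$\Pr(\mathcal U(z))\le w\,p^{0.03+0.485z^2}$.
\end{lemma}
\begin{proof}
For $y\in[0,1]$, Lemma~\ref{gauss} and (A4) give
\begin{equation}\label{tails}
\Pr(\text{sharp},\chi\ge y)\le Cp^{y^2},\qquad
\Pr(\text{not sharp},\chi\ge y)\le Cw^{-8}p^{0.03+0.97y^2}.
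\end{equation}
Divide the range of $(\chi_1,\chi_2)$ into squares of side $1/L$ and use
independence. This bounds the probability by $CL^2w^{-16}$ times a power of $p$.
When two, one or none of the children are sharp, the exponent is at least
\[
\tfrac12z^2+\tfrac1{32},\qquad0.03+\tfrac{0.97}{1.97}\max(z,\tfrac18)^2,\qquad
0.06+0.485z^2,
\]
respectively. Each exceeds $0.03+0.485z^2$ by at least $10^{-4}$, and
$p^{10^{-4}}=w^{100}$.
\end{proof}

For an optimal pair, (\ref{def}) gives
$|s_i|\le1+A_i+p^{1/3}(|y_i|-1)_++2\zeta$. Since $\lambda+\mu=1$, it follows that
\begin{equation}\label{size}
\tfrac12\textstyle\sum_i(|s_i|-1)_+\le
1.01\big(\bar A+\lambda p^{1/3}(|x|-1)_++2\zeta\big).
\end{equation}
Suppose that both children are tame and $|x|\le2$, so that
$|s_i|\le1+Cp^{1/3}$. Call an optimal pair \emph{positive} if $\xi_i^+<1$ and
$y_i\ge\xi_i^++w/200$ for both $i$. Then (\ref{def}) and (\ref{tol}) give
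\begin{equation}\label{pos}
s_i=1+O(t),\qquad s_i\ge1-t\big(w+(1-y_i)_+\big)-2\zeta .
\end{equation}
The mirror image of a positive pair is called \emph{negative}.

\begin{lemma}\label{merge}
Let both children be tame, let $|x|\le2$, and consider an optimal pair at $x$.
\begin{enumerate}
\item[(a)] The pair is positive if $\max_i\xi_i^+<1$,
$\lambda x+\mu\ge\max_i\xi_i^++w/100$ and
$2\lambda x\ge\xi_1^++\xi_2^++w/100$.
\item[(b)] The pair is positive or negative if $\max_i\chi_i<1$ and the four
numbers $\xi_i^\pm$ lie in an interval $[z,z+1/4]$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\xi_i^+<1$, there is a maximizer $s_i^+=1+O(t)$ at the field $\xi_i^+$. If
$\xi_i^->-1$, there is a maximizer $s_i^-=-1+O(t)$ at $\xi_i^-$. For all $s$,
\begin{equation}\label{supp}
u_i(s)\le u_i(s_i^\pm)+\xi_i^\pm(s_i^\pm-s).
\end{equation}

(a) Let $\Psi(s_1,s_2)=\mu s_1s_2+\sum_i(\lambda x-\xi_i^+)s_i$. Comparison with
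$(s_1^+,s_2^+)$ gives $\Psi(\cl s_1,\cl s_2)\ge\Psi(1,1)-Ct$. The function $\Psi$ is
affine in each variable, and at the other corners of $[-1,1]^2$ it is at most
$\Psi(1,1)-w/50$. Hence $s_i=1+O(t/w)$ and $y_i=\lambda x+\mu+O(w^2)$.

(b) Compare with $(s_1^+,s_2^+)$ and with $(s_1^-,s_2^-)$, and use
$s_1s_2\le\bar s^2$:
\[
(1-\bar s)\big[2(\lambda x-z)-\tfrac12+\mu(1+\bar s)\big]\le Ct,\qquad
(1+\bar s)\big[-2(\lambda x-z)+\mu(1-\bar s)\big]\le Ct .
\]
Multiply by $1+\bar s$ and $1-\bar s$, respectively, and add. This gives
$(2\mu-\frac12)(1-\bar s^2)\le Ct$. As $\mu>0.29$, both $s_i$ are $1+O(t)$ or both
are $-1+O(t)$. In the first case the second inequality gives
$\lambda x\ge z-Ct$, so $y_i\ge z+\mu-Ct$ and the pair is positive. The other case
is the mirror image.
\end{proof}

\begin{lemma}\label{step}
(A1) holds at level $n+1$, and
\begin{equation}\label{var}
v_{n+1}=2^{-2\eps}\rho^{-4}\E[\cl(W)^2]+O(pw).
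\end{equation}
There is a variable $X\ge0$ with $\E X\le Cpw+C\Pr(|W+1|\le2w)\le Cp$ such that
\begin{align}
|\rho(1+D')-1-\bar D+2\cdot\one_{W<-1}|&\le\bar\Omega+X,\label{Drec}\\
\rho\,\Omega'&\le\bar\Omega+2X.\label{Orec}
\end{align}
\end{lemma}
\begin{proof}
Let $\mathcal X$ be the union of $\mathcal U(\sqrt2-2w)$, the event that some
child is not tame, and the event $\{\max\xi_i^+\ge0.95,\ \min\xi_i^+\ge0.4\}$.
Since $0.95^2+0.4^2>1.06$, Lemma~\ref{pairs} and (\ref{tails}) give
$\Pr(\mathcal X)\le Cpw$. Work outside $\mathcal X$, and take an optimal pair at a
point with $|x-1|\le1.1w$.

\emph{Case 1: $\xi_1^++\xi_2^+\le\sqrt2-2w$.} Here $W>-1$. If
$\max\xi_i^+<0.95$, the pair is positive by Lemma~\ref{merge}(a). Otherwise one
child, say the second, has $\xi_2^+<0.4$, while
$y_2\ge\lambda-\mu-o(1)>0.41$. In either event, after relabelling,
$s_2=1+O(t)$ and $V_2=O(t)$. Hence $y_1\pm\zeta\in I$. By (\ref{def}), $s_1$ is
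within $\zeta$ of $[\varphi_1(1-w),\varphi_1(1+w)]$. If $V_1\le w/2$, then also
$y_2\pm\zeta\in I$, because $1.1\lambda+\mu/2<0.93$. If $V_1>w/2$, then
$t\le2w^2V_1$. Thus each $s_i$ is within $Cw^2\bar V+\zeta$ of
$[\varphi_i(1-w),\varphi_i(1+w)]$.

\emph{Case 2: $\xi_1^++\xi_2^+>\sqrt2-2w$.} Here both children are sharp,
$0.4<\xi_i<0.95$ and $|\xi_1-\xi_2|\le1/4$. Hence $V_i=O(t)$ and
$2\lambda W=-\xi_1-\xi_2+O(t)$. By Lemma~\ref{gauss}, this case has probability at
most $Cp$. By Lemma~\ref{merge}(b) and (\ref{supp}),
\begin{equation}\label{case2}
\max\cE_x=g_1(\xi_1)+g_2(\xi_2)+\mu+2\lambda|x+W|+O(t),
\end{equation}
and $s_i=\operatorname{sgn}(x+W)+O(t)$ unless $x+W=O(t)$.

Let $X=C(1+\bar A)$ on $\mathcal X\cup\{|W+1|\le2w\}$, and
$X=Cw^2\bar V+\zeta+Ct\one_{\text{Case 2}}$ elsewhere. By (A2), $\E X$ is bounded as
claimed. The two cases and (\ref{size}) show that, for all $|x-1|\le1.1w$,
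\begin{equation}\label{sand}
\bar\varphi(1-w)-X\le\hat\varphi(x)+2\cdot\one_{W<-1}\le\bar\varphi(1+w)+X .
\end{equation}
Averaging over $[1,1+\zeta]$ gives (\ref{Drec}). Taking expectations then gives
$|\rho-1|\le\omega_n+Cp$.

Next we claim that
\begin{equation}\label{energy}
\max\cE_\rho=g_1(1)+g_2(1)-\mu+2\lambda(\rho-1)+4\lambda(-1-W)_+
\end{equation}
up to an error of mean absolute value $O(pw)$. On $\mathcal X$ the error is
bounded by a polynomial in $\bar A$. In Case 2 it is $O(t)$, by (\ref{case2}) and
(\ref{shape}). In Case 1 use the identity
\[
\cE_\rho=\sum_i\big(u_i(s_i)+s_i\big)-\mu+\mu(s_1-1)(s_2-1)
+\lambda(\rho-1)(s_1+s_2).
\]
Evaluate it at a maximizing pair for the upper bound, and at $s_i=\varphi_i(1)$
for the lower bound. The error is $O(t\bar V+t|\rho-1|+\zeta)$. This proves the
claim.

Subtracting the mirror image of (\ref{energy}) gives $Y'=\rho^{-2}\cl(W)+R$ with
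$\E|R|\le Cpw$. Since $|Y'|\le C(1+\bar A)$ by (\ref{size}), we obtain (\ref{var}).
Lemma~\ref{gauss} and $|W|\le C(1+\bar A)$ give $\E(W^2-1)_+\le Cp$, so (A1)
follows. Now (\ref{slow}) gives $\rho I'\subset[1-1.1w,1+1.1w]$, and
(\ref{sand}) implies (\ref{Orec}).
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{apriori}}]
It remains to prove (A2)--(A4) at level $n+1$.

\emph{(A2).} By (\ref{Drec}), $\E|D'-\bar D|\le C(\omega_n+p)$. Iterate this over
$k$ levels, or down to level $0$ if $n<k$. We are left with an average of
independent copies of $D$. At level $0$ its mean absolute value is $O(p)$, by
(\ref{start}). At a positive level the copies are centered and have bounded
variance, so it is $O(2^{-k/2})$. Thus
\begin{equation}\label{Dbound}
\E|D'|\le Ck\big(p+\max_{n-k<i\le n}\omega_i\big).
\end{equation}
By (\ref{Orec}),
\begin{equation}\label{grow}
\omega_{n+1}\le\omega_n+Cp .
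\end{equation}
These two bounds give (A2).

\emph{(A3).} By (\ref{size}),
$|\varphi'(x)|\le1+1.1\bar A+0.8p^{1/3}(|x|-1)_++p^{2/3}$. Hence
$A'\le1.1\bar A+p^{2/3}$. If $\bar A\le p^{1/3}w/10$, the points $|x|\ge1+w'$ do not
contribute to $A'$. Then $A'$ is at most the larger of $V'$ and its mirror image.
Therefore $\Pr(A'>p^{2/3})=o(1)$, and H\"older's inequality gives
\[
\E\exp(A'/\sqrt{p'})\le1+o(1)+o(1)\,\|\exp(1.2\bar A/\sqrt p)\|_{3/2}\le3 .
\]
The norm is bounded by (A3) and independence of the children.

\emph{(A4).} Let $\mathcal G$ be the event that the children and the parent are
tame, and that for each of them $V$ and its mirror image are at most $tw$, with
the parameters of the respective level. Then
$\Pr(\mathcal G^c)\le Cp\tau^{-12}w^{-4}$. Work on $\mathcal G$. We have
$\chi_i\le1-w$, and the parent satisfies (\ref{tol}) on $[1-w',1]$.

Let $x\in[-1,1-w']$, and suppose that an optimal pair with
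$\bar s=\hat\varphi(\rho x)$ is positive. Then $1-y_i=\lambda(1-x)+O(t)$, and
(\ref{pos}) gives
\[
\varphi'(x)\ge1-t\big(w+\lambda(1-x)\big)-O(t^2)\ge1-t'(1+w'-x).
\]
So the parent satisfies (\ref{tol}) at $x$. This has two consequences.

First, under the hypothesis of Lemma~\ref{merge}(b), each $x\in[-1,1]$ satisfies
(\ref{tol}) or its mirror image. Since $\varphi'$ is monotone, the parent is
sharp. Thus, if the parent is not sharp, the four numbers $\xi_i^\pm$ span more
than $1/4$.

Second, let $0\le y\le1-w'$ and $(\xi')^+\ge y$. Then (\ref{tol}) fails at some
$x\in(y-w/100,1-w')$, so the hypothesis of Lemma~\ref{merge}(a) fails at $\rho x$.
Hence
\[
\max_i\xi_i^+\ge y^*:=\lambda y+\mu-w/50\qquad\text{or}\qquad
\xi_1^++\xi_2^+\ge\sqrt2y-w .
\]

Combining these with their mirror images, a parent that is not sharp and has
$\chi'\ge y$ forces $\max\chi_i\ge y^*$ or $\mathcal U((\sqrt2y-w)_+)$. The first
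alternative is impossible on $\mathcal G$ if $y^*>1-w$. Therefore
\[
\Pr(\text{parent not sharp},\chi'\ge y)\le
2G(y^*)+Cp^{(\lambda y+\mu)^2}+Cwp^{0.03+0.97y^2}+\Pr(\mathcal G^c).
\]
We have $1-y^*\le0.73(1-y)$, so $2G(y^*)\le0.78\,G(y)$. Also
$(\lambda y+\mu)^2\ge0.03+0.97y^2$ on $[0,1]$, because the difference is concave and
nonnegative at both ends. Since $G(y)\ge\frac12w^{-5}p^{0.03+0.97y^2}$, the last
three terms are $o(G(y))$. By (\ref{slow}), (A4) follows.
\end{proof}

\subsection{The flow equations}

The bound (\ref{grow}) allows errors to accumulate. The reason is that $x=1$ is
fixed by the map $x\mapsto\lambda x+\mu$, so jumps of $\varphi$ could stay near
$1$ for ever. We now show that the fluctuations of the sibling's spin remove them.

\begin{lemma}\label{kill}
Let $n\ge3k$. Suppose that $p_{\min}<p_i\le\eps^{0.9}$ and $\omega_i\le p_iL_i^2$
for all $i\le n+k$. Then
\[
\omega_{n+k}\le(1-\tau/L)\,\omega_n+p\tau^7 .
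\]
\end{lemma}
\begin{proof}
At the levels from $n-2k$ to $n+k$ we have $\E X\le Cp\tau^8$ by (\ref{clt}),
$|\rho-1|\le CpL^2$, and $\E|D|\le CpL^3$ by (\ref{Dbound}). Put $d=p/\tau$.

\emph{Step 1.} Iterate (\ref{Orec}) over $k$ levels. Up to a term of mean
$O(Lp\tau^8)$, $\Omega$ is at most twice an average of $2^k$ independent variables
with mean at most $1.1pL^2$ and bounded variance. So at the levels from $n-k$ to
$n+k$,
\begin{equation}\label{UI}
\E(\Omega-3pL^2)_+\le CLp\tau^8 .
\end{equation}

\emph{Step 2.} We show that at level $n$
\begin{equation}\label{anti}
\sup_z\Pr(z\le D\le z+28d)\le1-\tau/L .
\end{equation}
By (\ref{Drec}) and (\ref{UI}),
\[
D'\le\bar D-2\cdot\one_{W<-1}+CpL^2+X^*,\qquad X^*\ge0,\quad\E X^*\le CLp\tau^8 .
\]
Tame children have $\bar D\le o(1)$. Hence (\ref{clt}) gives
$\Pr(D'\le-1)\ge cp/\sqrt L$.

Choose $j<k$ with $40d\le2^{-j}\le80d$, and iterate the inequality down to the
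blocks $b$ of level $n-j$. Outside an event of probability $\tau^8$ we get
$D\le2^{-j}\sum_bD_b+d$. The event that some $D_b\le-1$ has probability at least
$c\tau/\sqrt L$. The event $2^{-j}\sum_b(D_b)_+\le d$ has probability at least $1/2$.
Both events are decreasing in the independent variables $D_b$, so they are
positively correlated by Harris's inequality. Thus $\Pr(D\le-38d)\ge\tau/L$. Since
also $\Pr(|D|\le d)\ge1/2$, (\ref{anti}) follows.

\emph{Step 3.} Let $\nu_i$ be the mean of the measure $\mathrm d\varphi$ at level
$i$, restricted to $(1-w_i,1+w_i]$. Its mass is $\omega_i$. Let $n\le i<n+k$.
Consider the event that the children are in Case~1 of Lemma~\ref{step} and that
both have $V\le w/2$ and $\Omega\le d$. By (A2) and (\ref{UI}), its complement has
probability at most $\tau^8$. By (\ref{Orec}) and (\ref{UI}), the complement
contributes at most $CL^2p\tau^8$ to $\nu_{i+1}$.

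On the event itself, an optimal pair at $\rho x$ with $x\in I'$ has
$y_1\pm\zeta\in I$ and $|s_2-1-D_2|\le d+\zeta$. So $y_1\pm\zeta$ is within $d$ of
$\lambda x+\mu(1+D_2)$, and the same holds with the children exchanged. Now use
(\ref{def}) and the independence of $\varphi_1$ and $D_2$. For every interval $Q$
we obtain
\[
\nu_{i+1}(Q)\le\E\,\nu_i\big(\lambda Q+\mu(1+D)+[-d,d]\big)+CL^2p\tau^8,
\]
where $D$ has the law of level $i$. Iterating from $Q=I_{n+k}$ gives
$\omega_{n+k}\le\E\,\nu_n(Q_0+\mu D)+p\tau^7$. Here $D$ has the law of level $n$, and
$Q_0$ is an independent interval of length at most $3w\lambda^k+2d/\mu\le8d$. As
$8/\mu<28$, (\ref{anti}) completes the proof.
\end{proof}

Let $n_0=\lceil\eps^{-2/3}\rceil$, let $n_1\le\infty$ be the first level with
$p=p_{\min}$, and put $K_n=v_n^{-1/2}$.

\begin{proposition}\label{flow}
Let $n\le n_1+\eps^{-2}$, and suppose that $p_i\le\eps^{0.9}$ for all
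$i\le\min(n,n_1)$. Then level $n$ is admissible, and $p_n=p_{\min}$ if $n\ge n_1$.
If $n_0\le n<n_1$, then
\begin{align}
-\log\rho_n&=(1+O(\eps^{2\gamma}))\,q(K_n),\label{flow1}\\
\log(v_{n+1}/v_n)&=(1+O(\eps^{2\gamma}))\,\psi(K_n)-2\eps\log2 .\label{flow2}
\end{align}
\end{proposition}
\begin{proof}
By (\ref{start}) and (\ref{grow}), $\omega_i/p_i\le C_1k$ for $i\le4k$. By
(\ref{slow}), $p$ changes over $k$ levels by a factor
$1+O(k\eps^{3/4})=1+o(\tau/L)$. So, whenever Lemma~\ref{kill} applies, the ratio
$z_i=\omega_i/(p_i\tau_i^l)$ with $l=0$ or $l=5$ satisfies
\[
z_i\le(1-\tau/(2L))\,z_{i-k}+2\tau^2\le\max\{1,(1-\tau/(4L))\,z_{i-k}\}.
\]
For $l=0$, induction gives $\omega_i/p_i\le C_1k$ for all $i\le n$ with $i<n_1$. At
each step, (\ref{grow}) supplies the hypothesis of Lemma~\ref{kill} at the newest
level. For $l=5$, we start from $z_i\le\eps^{-3}$ and have $\tau\ge\eps^{1/2}$.
Hence $\omega_i\le p\tau^5$ for those $i$ that are at least $n_0$.

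After level $n_1$, (A1) keeps $p=p_{\min}$, because $p\tau^{-11}=o(\eps/L)$. During
$\eps^{-2}=\tau^{-4}$ further steps, (\ref{grow}) gives $\omega\le Cp\tau^{-4}$. This
proves admissibility.

Let $n_0\le n<n_1$. By (\ref{Drec}) and (\ref{clt}), $\rho=1-q(K_n)+O(p\tau^5)$.
Gaussian integration by parts gives $\E[|Z|(|Z|-K)_+]=q(K)$, and therefore
$\E(Z^2-K^2)_+=2q-r$. Tame children have $|W|\le2$, so (\ref{clt}) yields
\[
\E[\cl(W)^2]=v\,\big(1-2q(K_n)+r(K_n)\big)+O(p\tau^8).
\]
Insert these formulas into (\ref{var}) and use $q(K_n)\asymp p/\sqrt L$.
\end{proof}

\subsection{From blocks to the infinite system}

Fix a level $n$. Consider a block of level $n+j$ with Hamiltonian
$\hat H_{n+j}-xa_nS$, and let $s_b=S_b/\Lambda_n$ for its sub-blocks of level $n$.
By (\ref{rec}), the field on $b$ is
\begin{equation}\label{cav}
y_b=x+\sum_{b'\ne b}c_{bb'}s_{b'},\qquad c_{bb'}=c_{b'b}\ge0,\qquad
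\sum_{b'}c_{bb'}=\sum_{i<j}\mu\lambda^i\le1 .
\end{equation}
Given the other spins, $s_b$ has weights proportional to
$\exp(\beta e_n(u_b(s)+y_bs))$. Its deficit $\Delta_b$ at $y_b$ thus exceeds $z$ with
probability at most $(2^n+1)\exp(-\beta e_nz)$. Hence
$\|\Delta_b\|_8\le C\vartheta$, where norms refer to $\E\langle\cdot\rangle$.

\begin{lemma}\label{moment}
Let level $n$ be admissible. Then $\|s_b\|_8\le1+Cp^{1/3}$ for all $j$ and
$|x|\le10$. Moreover $f_N\le4(\Lambda_n2^{-n})^2$ for $N\ge n$, and
\[
M(B)\le2\Lambda_n2^{-n}\quad(0\le B<10a_n),\qquad
M(10a_n)\ge\tfrac12\Lambda_n2^{-n}.
\]
\end{lemma}
\begin{proof}
Applying (\ref{def}) with $1$ in place of $\zeta$ gives
$|s_b|\le1+A_b+p^{1/3}|y_b|+\Delta_b$. By symmetry $\|s_b\|_8$ does not depend on $b$,
so $\|y_b-x\|_8\le\|s_b\|_8$. The first claim follows from (A3). Passing from
$H^{\rm RF}$ to $\hat H$ raises the coupling of $S^2$, and hence raises
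$\langle S^2\rangle$. This bounds $f_N$.

For $x=10$ we have $y_b\ge2$ except with probability $10^{-6}$. On that event
$s_b\ge\varphi_b(1)-\Delta_b$. So $1/2\le\E\langle s_b\rangle\le2$ by (A2). The two
Hamiltonians have the same limiting free energy, and convexity gives the bounds on
$M$.
\end{proof}

For lower bounds on $f_N$ we return to $H^{\rm RF}$. Since
$H_{n+1}^{\rm RF}=\hat H_{n+1}+J_{n+1}S^2/2$, the pair $(s_1,s_2)$ has weight
$\exp(\beta e\mathcal F)$, where $\mathcal F=\cE_0-\lambda\mu\bar s^2$. For every $y$,
\begin{equation}\label{free}
\mathcal F(s_1,s_2)\le g_1(y)+g_2(y)-2y\bar s+\mu^2\bar s^2 .
\end{equation}
As $\vartheta=o(1)$, the pairs with $\mathcal F\le\max\mathcal F-0.04$ have total
Gibbs probability $o(1)$.

\begin{lemma}\label{order}
If $n_1<\infty$ and $p_i\le\eps^{0.9}$ for all $i\le n_1$, then $m^2>0$.
\end{lemma}
\begin{proof}
Take $n=n_1+\lfloor\eps^{-2}\rfloor$. This level is admissible, $t=\eps^{150}$, and
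(A1) gives $v\le\sqrt p$. With probability $1-O(p^{0.02})$, a block is sharp and has
$|Y|\le t$. By (\ref{shape}) and (A3),
\[
\Xi=\sup_x\frac{|g(x)-g(0)-|x||}{1+x^2}\qquad\text{satisfies}\qquad
\|\Xi\|_4\le Ct .
\]
In this proof we use the unit $2^j\Lambda_n$ at level $n+j$, and write $g^{(j)}$ for
the resulting function. Put
\[
P_j(x)=\frac1{\beta(2\lambda)^je_n}
\log\Tr\exp\big(-\beta(\hat H_{n+j}-x\lambda^ja_nS)\big),\qquad
\Gamma_j(x)=\E[P_j(x)-P_j(0)].
\]
Then $0\le P_j-g^{(j)}\le C\vartheta\,1.3^{-j}$. The function $\Gamma_j$ is even and
convex. By Lemma~\ref{moment}, its slope on $[0,10)$ is at most $1+\eps$.

\emph{Concentration.} Let $|x|\le10$ and $U=P_j(x)-(2\lambda)^{-j}\sum_bg_b(0)$.
Resample the fields of one level-$n$ block $b$, obtaining $U^b$ and
$\tilde\Xi_b$. Jensen's inequality in the original Gibbs measure gives
\[
U-U^b\le(2\lambda)^{-j}\big[(\Xi_b+\tilde\Xi_b)(1+\langle y_b^2\rangle)
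+\vartheta\big].
\]
The Efron--Stein inequality $\operatorname{Var}U\le\sum_b\E(U-U^b)_+^2$
\cite[Theorem~3.1]{BLM} and Lemma~\ref{moment} yield
$\operatorname{Var}U\le Ct_j^2$, where $t_j=t2^{-\eps j}$. Apply this on a grid of
mesh $t_j^{2/3}$ in $[-6,6]$ and interpolate by convexity. For a suitable random
constant $c^*$, we get $\E\sup_{|x|\le5}|g^{(j)}-c^*-\Gamma_j|\le Ct_j^{2/3}$. Call
the block \emph{typical} if this supremum is at most $d_j^2$, where
$d_j=t_j^{1/4}$. A block is typical with probability $1-o(1)$, and
$\sum_jd_j\le\eps$.

\emph{Recursion.} Let $\Pi_j$ be the maximum of $\Gamma_j(y)-y^2/(2\mu)$ on
$[-5,5]$, attained at $y=\mu z_j\ge0$. The slope bound gives $z_j\le1+\eps$, and
convexity gives $\Pi_j\le\mu z_j^2/2$. Choose a realization in which two children of
level $n+j$ and their parent are typical. An optimal pair at $0$ with
$\bar s=\hat\varphi(0)$ has $|\bar s|\le2$. Since
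$s_1s_2\le\bar s(s_1+s_2)-\bar s^2$,
\[
\cE_0(s_1,s_2)\le\sum_i\big(g_i(\mu\bar s)-\mu\bar s^2/2\big)
\le c_1^*+c_2^*+2\Pi_j+2d_j^2 .
\]
On the other hand, comparing $g_i$ at $\mu z_j$ and at $\mu z_j\pm d_j$ gives
$\varphi_i(\mu z_j)=z_j+O(d_j)$. At this pair, for $0\le x\le5$,
\[
\cE_x=c_1^*+c_2^*+2\Pi_j+2\lambda xz_j+O(d_j).
\]
Hence $\Gamma_{j+1}(x)\ge z_jx-Cd_j$. Taking $x=\mu z_j$ gives
$\Pi_{j+1}\ge\Pi_j-Cd_j$. Since $\Pi_0\ge\mu/2-Ct$, we conclude that
$z_j\ge1-C\eps$ and $\Gamma_j(x)=|x|+O(\eps)$ on $[-5,5]$, for all $j$.

\emph{Order.} For typical children, the pair $s_i=\varphi_i(2)=1+O(\eps)$ has
$\mathcal F=c_1^*+c_2^*+\mu^2+O(\eps)$. By (\ref{free}) with $y=0$, pairs with
$\bar s^2\le1/2$ are lower by at least $0.04$. Thus
$f_N\ge(\Lambda_n2^{-n})^2/3$ for all $N>n$.
\end{proof}

\subsection{The critical point}

\begin{proof}[\textbf{Proof of Theorem \ref{main}(i)--(v)}]
Put $K_\pm=K_*\pm\eps^\gamma$. By (\ref{start}), (\ref{slow}) and
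Proposition~\ref{flow}, level $n_0$ is admissible and
\begin{equation}\label{n0}
v_{n_0}=h^2/a_*^2+O(\eps^{0.13}).
\end{equation}
Follow the flow until the first $n\ge n_0$ with $K_n\notin[K_-,K_+]$. All levels up
to that one are admissible. Let $\mathcal O$ be the set of $h$ for which the exit is
upwards, and $\mathcal D$ the set for which it is downwards.

For large $K$, the derivative of $\log\psi$ is at most $-1$. So (\ref{flow2}) shows
that $K_n=K_-$ implies $K_{n+1}<K_-$. It also shows that $K_n\ge K_+$ and $n<n_1$
imply $\log(K_{n+1}/K_n)\ge c\eps^{1+\gamma}$. Thus a trajectory that exits on one
side has never touched the other endpoint. Each $\Lambda_n$ and $v_n$ is continuous
in $h$, by dominated convergence. Hence $\mathcal O$ and $\mathcal D$ are open.

If $h\in\mathcal O$, then $K_n$ increases until $p=p_{\min}$, and Lemma~\ref{order}
gives $m^2>0$. By (\ref{n0}), $\mathcal O$ contains
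$(0,a_*/(K_*+2\eps^\gamma)]$, and $\mathcal D$ contains $a_*/(K_*-2\eps^\gamma)$. So
$h^*=\inf\{h>0:h\notin\mathcal O\}$ lies between these values and belongs to neither
set. At $h^*$ we have $K_n\in[K_-,K_+]$ for all $n\ge n_0$, and every level is
admissible. By (\ref{flow1}) and the definition of $\kappa$,
\begin{equation}\label{rate}
-2\log_2\rho_n=2\eps-\kappa+O(\eps^{1+\gamma/2})\qquad(n\ge n_0).
\end{equation}
Thus $\Lambda_n2^{-n}=\prod_{i<n}\rho_i\to0$, and Lemma~\ref{moment} gives
$m^2=M(0)=0$. Therefore $h^*=h_c$, which proves (i).

For fixed $n$, level $n$ is admissible for all $h$ near $h_c$, by continuity and
Proposition~\ref{flow}. Hence
$\limsup_{h\to h_c}M(0)\le2\Lambda_n(h_c)2^{-n}$. Letting $n\to\infty$ proves (ii).

Now let $h=h_c$ and $N=n+1$ with $n\ge n_0$. With probability $1-o(1)$, both children
are sharp and $|Y_i|\le0.02$. Put $c^+=g_1(\xi_1)+g_2(\xi_2)+2\lambda W$. By
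(\ref{shape}), the pair $s_i=\varphi_i(1)$ has $\mathcal F=c^++\mu^2+O(t)$. Using
(\ref{free}) with $y=0.02$ and with $y=\bar s$, respectively, we get
\[
\mathcal F\le c^++Ct+
\begin{cases}0.04(1-\bar s)+\mu^2\bar s^2,&0\le\bar s\le1,\\
\mu^2,&\bar s\ge1.\end{cases}
\]
So the maximum over $\bar s>0$ is $c^++\mu^2+O(t)$, and pairs with
$0\le\bar s\le1/2$ are lower by at least $0.04$. The mirror statements hold too.
Together with Lemma~\ref{moment}, this gives
\[
f_N\asymp(\Lambda_n2^{-n})^2,\qquad E_N\asymp e_n,\qquad B_N\asymp a_n .
\]
Part (iii) follows from (\ref{rate}). Part (iv) follows from Lemma~\ref{moment} at
levels within a bounded distance of $n$, since $a_{i+1}/a_i=\lambda\rho_i$. On the
same event,
\[
F_N^+-F_N^-=e_n(4\lambda W+O(t)),\qquad\min(F_N^+,F_N^-)-F_N^0\ge0.03e_n .
\]
By (\ref{clt}), the distribution function of $K_*W$ is within $o(1)$ of that of $Z$.
This proves (v).
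\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}(vi)}]
Fix $d\in(0,0.05)$ and let $h\ge(1+10d)a_*/K_*$. We show that $M(0)=0$ when $\eps$
is small in terms of $d$. Use the units $\Lambda_n=2^{(1-\eps)n}/(1-2d)$. Then
$a_n=a_*2^{-n/2}/(1-2d)$ and $\vartheta\le\zeta^3$.

The average of Gaussian fields over a block is independent of their deviations
from it. So at every level $\varphi$ has the law of $\varphi^0(\cdot+\varsigma Z)$,
where $\varsigma=(1+7d)/K_*$ and $\varphi^0$ is nondecreasing and independent of
$Z$. Put $\pi_d=\Pr(1+d<\varsigma|Z|<2)\ge\eps^{1-d}$. The density of
$|x_0+\varsigma Z|$ is that of $\varsigma|Z|$ times an increasing function. Hence
each translate of this Gaussian puts at least a fraction $\pi_d$ of its mass on
$[-2,2]$ outside $[-1-d,1+d]$. Since $\E\varphi$ is odd,
\begin{equation}\label{loss}
\E\varphi(1+d)\le(1-\pi_d)\,\E\varphi(2).
\end{equation}

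Let $j=\lceil10\log_2(1/\eps)\rceil$. We claim that each block of level
$n=0,j,2j,\dots$ carries a variable $Q\ge0$, determined by its fields, such that
\[
\varphi(x)\le Q+\tfrac12(x-1)_+\quad(x\in\mathbb R),\qquad\E Q^2\le4,\qquad
\E Q^*\le1-2d,
\]
where $Q^*=Q+(Q-1+d)_+$. For $n=0$ take $Q=1-2d$. Assume the claim at level $n$. In
any configuration of a larger block in the field $xa_n$, (\ref{def}) and
(\ref{cav}) give
\[
s_b\le Q_b+\tfrac12(y_b-1)_++\zeta+\Delta_b/\zeta,\qquad
(y_b-1)_+\le(x-d)_++\sum_{b'}c_{bb'}(s_{b'}-1+d)_+ .
\]
Write $\av$ for the average over $b$. Eliminating $\av(y_b-1)_+$, we get
\begin{equation}\label{super}
\av s_b\le\av Q_b^*+(x-d)_++2\zeta+2\av\Delta_b/\zeta .
\end{equation}

Let $\varphi'$ belong to level $n+j$. The value $\varphi'(x)$ is realized by a vector
$(s_b)$ with deficits at most $2^j\vartheta\le\zeta^2$ in the field $2^{-j/2}xa_n$.
Hence
\[
\varphi'(x)\le T+\tfrac12(x-2)_+,\qquad
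T=2^{\eps j}\max(\av Q_b^*+4\zeta,\,1-2d).
\]
By independence, $\|T-(1-2d)\|_2\le C\eps j$. The variable
$Q'=\max(\varphi'(1+d),T-d/2)\le T$ has the first two required properties, and
$\E(Q'-1+d)_+\le C\eps j$.

Let $U=T-\varphi'(1+d)\ge0$. By (\ref{loss}), $\E U\ge\pi_d/2$. Also $U$ is at most
$T$ plus its mirror image, so $\E(U-2)_+\le C\eps j$. Therefore
\[
\E(T-Q')=\E\min(U,d/2)\ge\tfrac d4(\pi_d/2-C\eps j).
\]
As $\eps j=o(d\pi_d)$, the third property follows, and the claim is proved.

Finally, average (\ref{super}) with $x=d$ in the Gibbs measure of arbitrarily large
blocks. This gives $M(0)\le\Lambda_n2^{-n}$, which tends to zero.
\end{proof}

\section{Discussions}

The derivation of (\ref{pred}) in~\cite{MG,PR} takes the random field on a critical
block to scale like the average of the bare fields, that is, like $2^{-N/2}$. The
proof shows what this omits. For Gaussian $W$, the clipped field $\cl(W)$ is
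$(1-q)W$ plus an uncorrelated remainder of variance $(r-q^2)v$. The linear part
shrinks at the same rate as the effective spin, and by itself it would give
(\ref{pred}). The remainder is new disorder, created at every level, and it
produces $\kappa$.

The theorem has limits. The constant $\eps_0$ is extremely small. The exponents are
confined to intervals of length $O(\eps^{1+c})$, but we have not shown that they
converge as $N\to\infty$. Nor have we excluded a return of order above $h_c$. For
Gaussian fields, part (vi) confines any such return to a window of relative width
$o(1)$.

We have also not determined the correlation length exponent $\nu$. Formal
linearization of (\ref{flow2}) at $K_*$ suggests
\[
\frac1\nu\approx-\frac{K_*}{2\log2}\,\frac{\mathrm d\psi}{\mathrm dK}(K_*)
\sim2\eps\log(1/\eps).
\]
At $\alpha=1.465$ the first expression is about $0.22$, and the numerical value
in~\cite{PR} is $0.197(2)$. A proof would require bounds on the derivatives of our
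error terms. The other natural problems are the whole interval $4/3<\alpha<3/2$ and
the translation-invariant chain.

\end{document}
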